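# Minimal Riesz energy points need not have optimal discrepancy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove lower bounds for the spherical cap discrepancy of minimizers of the Riesz $s$-energy on $\mathbb S^2$. For every fixed large $s$ the discrepancy is at least $cN^{-3/4}(\log N)^{3/4}/\log\log N$, which is of larger order than Beck's upper bound for the smallest possible discrepancy. The gap becomes a power of $N$ when $s$ grows like a power of $N$. Best packings have discrepancy at least $cN^{-2/3}$.

## 1. Introduction and main results

The Riesz $s$-energy of a set $X_N=\{x_1,\dots,x_N\}\subset\mathbb S^2$ is
$$E_s(X_N)=\sum_{i\ne j}|x_i-x_j|^{-s},\qquad s>0,$$
with the logarithmic kernel when $s=0$. A minimizer for $s=\infty$ means a best packing, that is, a set maximizing $\min_{i\neq j}|x_i-x_j|$. Minimizers are asymptotically uniformly distributed for every $s$, see [BHS]. This is quantified by the spherical cap discrepancy
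$$\mathcal D(X_N)=\sup_D\Big|\frac{\#(X_N\cap D)}N-\widetilde\sigma(D)\Big|,$$
where $D$ runs over all caps and $\widetilde\sigma$ is the normalized surface measure. The benchmark is due to Beck [B1, B2], see also [BB]:
$$N^{-3/4}\lesssim\inf_{X_N}\mathcal D(X_N)\lesssim N^{-3/4}(\log N)^{1/2}.\tag{1.1}$$

Work on the discrepancy of minimizers has concerned upper bounds. For $s=1$, Götz [G] obtained $O(N^{-1/2}\log N)$, after results of Kleiner and Sjögren and a conjecture of Korevaar. For $s=0$, Wolff obtained $O(N^{-1/3})$. Marzo and Mas [MM] extended his method and proved $O(N^{-(2-s)/(6-s)})$ for $0\le s<2$, improving bounds of Brauchart. They also pointed out how far these estimates are from (1.1).

This leaves the question of whether minimizing the energy produces sets of optimal discrepancy. To our knowledge, no lower bound for minimizers of larger order than $N^{-3/4}$ was known for any $s$. We show that the answer is negative for all large $s$.

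**Theorem 1.1.** *There is $s_0$ such that, for each fixed $s\in[s_0,\infty)$ and all large $N$, every minimizer $X_N$ of the Riesz $s$-energy on $\mathbb S^2$ satisfies*
$$\mathcal D(X_N)\ge c_s\,N^{-3/4}\,\frac{(\log N)^{3/4}}{\log\log N}.$$
*In particular, $\mathcal D(X_N)/\inf_{Y_N}\mathcal D(Y_N)\to\infty$.*

The second theorem is uniform in $s$. Put
$$s_*=\min(s,N^{1/3}),\qquad \kappa=\log(2N^{1/3}/s_*).$$

**Theorem 1.2.** *There are absolute constants $c,N_0>0$ such that, for $N\ge N_0$ and $s_0\le s\le\infty$, every minimizer satisfies*
$$\mathcal D(X_N)\ge c\,(s_*/\kappa)^{1/4}N^{-3/4}.$$
*In particular, $\mathcal D(X_N)\ge cN^{-2/3}$ when $s\ge N^{1/3}$, and so for all best packings.*

**Remark 1.3.** We do not compute $s_0$, and we do not determine the exact order of the discrepancy. The range $0\le s<2$ of [MM] is not covered. Minimality enters only through Theorem 1.5 below, so an analogue of that estimate is all that is missing for smaller $s$. The recent proof of the universal optimality of the triangular lattice [O] may provide one. We do not use it here.

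### 1.1. Local defects

We dilate the sphere to $S=L\mathbb S^2$, with $L\approx\sqrt N$, so that neighbouring points are at distance about one.

**Definition 1.4.** Let $X$ be a subset of $S$ or of the plane. For $x\in X$, let $1+t_j(x)$ be the distance from $x$ to its $j$th nearest neighbour. The *defect* of $x$ and the *uncovered set* are
$$\mu(x)=\min\Big(1,\sum_{j=1}^6|t_j(x)|\Big),\qquad U=\{p:\operatorname{dist}(p,X)\ge1\}.$$

**Theorem 1.5.** *Let $N\ge N_0$ and $s_0\le s\le\infty$, and let $X_N$ be a minimizer. There is $L\approx\sqrt N$ such that $X=LX_N$ is $c$-separated and*
$$|U|+\sum_{x\in X}\min\big(s\mu(x)^2,\mu(x)\big)\lesssim F:=(s_*\kappa N)^{1/2}.$$
*The constants are absolute. For $s=\infty$ the minimum is read as $\mu(x)$.*

Thus a minimizer is a triangular crystal with few defects. Its rows can turn only by means of dislocations, and each dislocation costs a logarithm. So the rows turn slowly. This forces some circle to be nearly parallel to them at many places, which produces a cap of large discrepancy.

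Several ingredients have earlier sources.

- The proof of Theorem 1.5 follows ideas of Fejes Tóth [FT] and Theil [T]. The competitor adds dislocations to the patchwork of Habicht and van der Waerden [HW, W], which Steinerberger [S] recently used for Riesz energies.
- The logarithmic cost of dislocations is classical [RS], with rigorous continuum versions in [MSZ, LL]. We use a rigidity inequality from [MSZ], stated in Section 3.
- Section 4 ends with a form of the linearity test of [BLR]. The count in Section 5 is modelled on Kaufman's projection argument [K].
- Aligned rows are a known source of discrepancy for explicit point sets, see [E].

### 1.2. Notation

We identify $\mathbb R^2$ with $\mathbb C$, and a dot denotes the real inner product. Area is $|\cdot|$, the mean of $f$ over $B$ is $\langle f\rangle_B$, and $B_r=B(0,r)$. We put $\Lambda=\mathbb Z+e^{i\pi/3}\mathbb Z$ and $k_0=4\pi/\sqrt3$, so that $(ik_0)\cdot\lambda\in2\pi\mathbb Z$ for $\lambda\in\Lambda$. We fix a smooth radial $\phi\ge0$ supported in $B_1$, with $\int\phi=1$ and $\widehat\phi\ge0$, and put $\phi_r=r^{-2}\phi(\cdot/r)$. Implicit constants are absolute unless stated otherwise.

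### 1.3. Structure of the article

Section 2 proves Theorem 1.5. Sections 3 and 4 concern planar sets with small defect, in the $L^2$ and $L^1$ senses respectively, and are independent of each other. Section 5 deduces Theorems 1.1 and 1.2.

## 2. Estimates of the local defect

In this section we bound the defect by a renormalized energy and then construct a competitor. Throughout, $L$ and $s\ge s_0$ are large.

### 2.1. The renormalized energy

**Lemma 2.1.** *Let $\eta$ be small, with $\eta\ge1/L$ if $X\subset S$. Suppose that $\mu(x)\le\eta$ and that $X\cap B(x,2)$ is $(1-\eta)$-separated. Then the six nearest neighbours of $x$ lie within $O(\eta)$ of the vertices of a regular unit hexagon centred at $x$, and there is no further point within distance $3/2$.*

*Proof.* The six consecutive angles are at least $\pi/3-O(\eta)$ and add up to $2\pi$. A seventh point would be within $0.81+O(\eta)$ of one of the six. ∎

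Fix a small absolute $\mu_0$, and call $x$ *regular* if $\mu(x)\le\mu_0$. Let $V(x)$ be the area of the part of the Voronoi cell of $x$ outside $U$.

**Lemma 2.2.** *There is $\eta_0>0$ such that the following holds for $(1-\eta_0)$-separated sets $X\subset S$. If $x$ is regular, then*
$$V(x)-\frac{\sqrt3}2-\frac1{2\sqrt3}\sum_{j=1}^6t_j(x)\ge-C\big(\mu(x)^2+L^{-1}\big).$$
*The left side is $O(\eta^2+L^{-1})$ if the neighbours are within $\eta$ of a regular unit hexagon. If $x$ is not regular, then $V(x)\ge\sqrt3/2+c$.*

*Proof.* We may work in the tangent plane, with error $O(1/L)$. The cell contains $B(x,1/\sqrt3)$ minus one circular segment for each point at distance $r<2/\sqrt3$. This segment has area
$$\omega(\varphi)=\tfrac13(\varphi-\sin\varphi\cos\varphi),\qquad \cos\varphi=\sqrt3\,r/2.$$
At $r=1$ we have $\varphi=\pi/6$ and $\pi/3-6\omega=\sqrt3/2$, and the derivative of $\omega$ in $r$ is $-1/(2\sqrt3)$. This gives the first claim. For the second, the overlaps of the segments and the corners of the cell outside the disc have area $O(\eta^2)$.

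For the last claim, by compactness it suffices to consider $1$-separated planar sets and show that $V(x)\le\sqrt3/2$ forces $\mu(x)=0$. An open disc of radius $1/\sqrt3$ contains at most two points, so the segments are disjoint and $\sum\varphi\le\pi$. Also $\varphi\le\pi/6$, and $\omega$ is strictly convex with $\omega(0)=0$. Hence $\sum\omega(\varphi)\le6\omega(\pi/6)$, with equality only when six of the angles equal $\pi/6$. ∎

Let $\zeta=\sum_{\lambda\in\Lambda\setminus\{0\}}|\lambda|^{-s}\in[6,7]$.

**Lemma 2.3.** *Let $s<\infty$ and let $X\subset S$ be $(1-\eta_0)$-separated. Put $Q=L+\sum\mu(x)^2$ and $\Sigma=\sum_{x\text{ regular}}\sum_{j\le6}t_j(x)$. Then*
$$\sum_{|x-y|>3/2}|x-y|^{-s}=(\zeta-6)\Big(\#X-\frac s6\Sigma\Big)+O(0.9^sQ).$$

*Proof.* Below, $A$ is an absolute exponent that may change from line to line. For $\rho\ge1$, call $x$ *$\rho$-flat* if
$$L^{-1}+\sum_{|y-x|\le10\rho}\mu(y)\le c\rho^{-4}.$$
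By Chebyshev's inequality, only $O(\rho^AQ)$ points are not $\rho$-flat. If $x$ is $\rho$-flat, gluing the hexagons of Lemma 2.1 shows that, in $B(x,5\rho)$, the set $X$ matches a copy of $\Lambda$ point by point with error at most $1/100$.

A *flag* $\xi$ is a regular point together with one of its six neighbours. Let $1+t(\xi)$ be its length, so that $\Sigma=\sum_\xi t(\xi)$. Take $\lambda\in\Lambda$ with $|\lambda|>1$ and a flag $\xi$ at a $|\lambda|$-flat point $x$. Match $\xi$ with $(0,1)$, preserving orientation, and let $d_\lambda(\xi)$ be the distance from $x$ to the point matched with $\lambda$.

Join $0$ to $\lambda$ by a strip of $O(|\lambda|)$ lattice triangles. In the plane, the distance between the ends of the strip is a smooth function of its side lengths. This function is homogeneous of degree one, with first and second derivatives $O(|\lambda|^A)$. Therefore
$$d_\lambda(\xi)=|\lambda|+\sum_ic_i\,t(T_i\xi)+O\Big(|\lambda|^A\Big(L^{-1}+\sum_{|y-x|\le10|\lambda|}\mu(y)^2\Big)\Big),\qquad\sum_ic_i=|\lambda|,$$
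where $T_i\xi$ is the flag matched with the $i$th side. Each $T_i$ is injective, and omits only flags at points that are not $C|\lambda|$-flat. Taylor's formula now gives
$$\sum_\xi d_\lambda(\xi)^{-s}=|\lambda|^{-s}(6\#X-s\Sigma)+O\big(s^2|\lambda|^A(0.99|\lambda|)^{-s}Q\big).$$
Sum over $\lambda$ and divide by six. A pair $(x,y)$ is missed only if $x$ is not $2|x-y|$-flat. Summing dyadically in $|x-y|>3/2$, these pairs contribute $O(0.9^sQ)$. ∎

Define
$$\mathcal F(X)=4\pi L^2-\frac{\sqrt3}2\#X+\frac{\sqrt3}{s\zeta}\big(E_s(X)-\zeta\#X\big).$$
For $s=\infty$ we drop the last term and consider only $1$-separated sets. Put $\psi(t)=t+((1+t)^{-s}-1)/s$. Since $4\pi L^2=|U|+\sum V(x)$, Lemma 2.3 gives, for $(1-\eta_0)$-separated $X$,
$$\begin{aligned}\mathcal F(X)={}&|U|+\sum_{x\text{ regular}}\Big(V(x)-\frac{\sqrt3}2-\frac1{2\sqrt3}\sum_{j\le6}t_j+\frac{\sqrt3}\zeta\sum_{j\le6}\psi(t_j)\Big)\\&+\sum_{x\text{ not regular}}\Big(V(x)-\frac{\sqrt3}2+\frac{\sqrt3}{s\zeta}\Big(\sum_{0<|y-x|\le3/2}|x-y|^{-s}-6\Big)\Big)+O(0.9^sQ).\end{aligned}\tag{2.1}$$
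The function $\psi$ is convex, $\psi(0)=\psi'(0)=0$, and $\psi''\gtrsim s$ for $t\le1/s$. Hence $\psi(t)\gtrsim\min(st^2,|t|)$. As $\mu_0$ is small and $s_0$ is large, this absorbs the quadratic errors, and Lemma 2.2 yields
$$|U|+\sum\min(s\mu^2,\mu)\lesssim\mathcal F(X)+CL.\tag{2.2}$$
For $s=\infty$ all $t_j$ are nonnegative, and (2.2) follows directly from Lemma 2.2.

### 2.2. A competitor

**Proposition 2.4.** *There are $L\approx\sqrt N$ and an $N$ point set $Y\subset S$ with $\mathcal F(Y)\lesssim F$. It is $1$-separated if $s=\infty$.*

*Proof.* For any $L$ with $N\le8\pi L^2/\sqrt3\le2N$, we construct $Y$ with
$$\#Y=8\pi L^2/\sqrt3+O(F),\qquad\mathcal F(Y)\lesssim F.\tag{2.3}$$
We then choose $8\pi L^2/\sqrt3=N+CF$ and remove the $O(F)$ surplus points. Each removal increases $\mathcal F$ by at most $O(1)$.

Divide $S$ into the Voronoi cells of a maximal $R$-separated set. These are $O(L^2/R^2)$ convex polygons of diameter $O(R)$, with boundedly many sides.

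If $s\ge N^{1/3}$, take $R=L^{2/3}$. In each cell, lift a copy of $\Lambda$ orthogonally from the tangent plane at its centre, and delete the points within distance one of the boundary. The result is $1$-separated, so $E_s(Y)\lesssim N$. The error in the count is $O(R^2+L^2/R)$. This gives (2.3).

If $s\le N^{1/3}$, take $R=L/\sqrt{s\kappa}$ and $H=L/\sqrt R$. Then $s\lesssim H\lesssim R$ and $\log(2+H/s)\lesssim\kappa$. In each cell use longitude and latitude $(u,v)$, measured in arc length and vanishing at its centre. The metric is $c(v)^2du^2+dv^2$, where $c(v)=\cos(v/L)$ and $|c'|\lesssim H^{-2}$.

Let $c_j$ be the mean of $c$ on $[jH,(j+1)H]$. Let $\tau_j(u)$ be $(c_{j-1}-c_j)u$ minus its nearest integer. This sawtooth function has slope $O(1/H)$, and its jumps are $\gtrsim H$ apart. If $\tau_j$ jumps at $u$, call $(u,jH)$ a *core*, and call $[u-s,u+s]\times\{jH\}$ a *slit*. For $0\le y<H$ put
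$$\Phi(u,jH+y)=c_ju+\Big(1-\frac yH\Big)\langle\tau_j\rangle_{[u-s-y,\,u+s+y]}.$$
Modulo one, $\Phi$ is continuous off the slits. Differentiating, we get
$$|\partial_u\Phi-c(v)|+|\partial_v\Phi|\lesssim\eta:=\frac1H+\frac1{s+\operatorname{dist}(\cdot,\text{cores})}.$$
Let $Y$ consist of the points with $v=n\sqrt3/2$ and $\Phi\in n/2+\mathbb Z$, for $n\in\mathbb Z$, except those within distance two of a slit or a cell boundary.

The map $(\Phi,v)$ is a local isometry up to $O(\eta)$, and $Y$ is locally the preimage of $\Lambda$. So $Y$ is $(1-C/s)$-separated. At distance more than ten from the slits and boundaries, the neighbours of $x$ form a regular hexagon up to $O(\eta(x))$. Such a point contributes $O(s\eta(x)^2+1/L)$ to (2.1), and any other point contributes $O(1)$. The set $U$ lies within bounded distance of the slits and boundaries. There are $O(L^2/H^2)$ cores, so
$$\mathcal F(Y)\lesssim\frac{L^2}R+\frac{sL^2}{H^2}\log\Big(2+\frac Hs\Big)+L\lesssim F.$$

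It remains to count the points. Before the deletions, an interval $I$ of a row in the $j$th strip contains $c_j|I|+O(1)$ points. The length $l(v)$ of the horizontal section of a cell has total variation $O(R)$. In each strip, $c_j-c$ has mean zero and size $O(1/H)$. So the cell contains $\frac2{\sqrt3}\int c\,l\,dv+O(R)$ points, and the integral is its area. In total, $O(L^2/R+sL^2/H^2)$ points are deleted. This proves (2.3). ∎

*Proof of Theorem 1.5.* Take $L$ from Proposition 2.4. By minimality $\mathcal F(X)\lesssim F$, and clearly $L\lesssim F$. For $s=\infty$ we conclude by (2.2).

Let $s<\infty$. For a small $c$, the points at distance at least $c$ from $X$ fill half of $S$. On that set the mean of $\sum_{y\in X}|\cdot-y|^{-s}$ is $O(c^{-s})$. Moving one point cannot lower the energy, so $X$ is $c'$-separated.

Let $X'$ be obtained by deleting the $n$ points that have a neighbour closer than $1-\eta_0$. This lowers $E_s$ by at least $n(1-\eta_0)^{-s}$, so $\mathcal F(X')\le\mathcal F(X)-n$ for $s\ge s_0$. Applying (2.2) to $X'$ gives $n\lesssim F$ and the required bound for $X'$. Restoring the deleted points shrinks $U$ and changes $\mu$ at only $O(n)$ points. ∎

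## 3. Estimates of the lattice orientation

Here we show that the orientation of a planar set with small squared defect varies slowly. In this section and the next, $P\subset\mathbb C$ is $c$-separated, $a(p)$ is a point of $P$ nearest to $p$, and
$$M(p)=\mathbf 1_U(p)+\sum_{|x-p|\le10}\mu(x).$$
By Lemma 2.1 there is $M_0>0$ with the following property. If $M(p)\le M_0$, then in $B(p,5)$ the set $P$ matches a copy $\Lambda_p\ni a(p)$ of $\Lambda$ point by point, with error $O(M(p))$. If $M(p)>M_0$, let $\Lambda_p$ be any copy through $a(p)$; the pointwise estimates by $M(p)$ below are then trivial. Put $w(p)=u^6$, where $u$ is any unit edge vector of $\Lambda_p$.

A disc $B$ is *$\epsilon$-coherent with wave vector $k$* if $|U\cap B|\le\epsilon|B|$ and
$$\big\langle|e^{ik\cdot a}-z_0|\big\rangle_B\le\epsilon\quad\text{for some constant }z_0\text{ with }|z_0|=1.$$

**Proposition 3.1.** *There is an absolute $\gamma>0$ such that the following holds for small $\epsilon>0$ and $\ell\geq\ell_0(\epsilon)$. Put*
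$$T=\ell^{\gamma/\log\log\ell},\qquad R=\frac{\epsilon\ell}{\sqrt T},\qquad g=\frac{T\log\log\ell}{\ell^2\log\ell},$$
*and suppose that $\int_{B_{10\ell}}M^2\le T$. After a rotation, there are a set $\mathcal G\subset B_{2\ell}$ and a real function $\theta=O(T/R)$ on $\mathcal G$ such that:*

*(a) For $p\in\mathcal G$, the disc $B(p,R)$ is $C\sqrt\epsilon$-coherent with wave vector $ik_0e^{i\theta(p)}$.*

*(b) If $1/(gR)\le|h|\le\ell$, then for at least half of the points $p\in B_\ell$ we have $p,p+h\in\mathcal G$ and $|\theta(p+h)-\theta(p)|\le C_1g|h|$.*

### 3.1. A nearly closed form

**Lemma 3.2.** *There is a bounded complex $1$-form $\alpha$, with $d\alpha=\nu\,dx\wedge dy$, such that*
$$|\alpha-w\,dz|\lesssim M,\qquad|\nu|\lesssim M^2.$$
*Moreover, for every square $Q$ of side at least one,*
$$\operatorname{dist}\Big(\int_Q\nu,\ 6\Lambda\Big)\lesssim\int_{\operatorname{dist}(p,\partial Q)\le2}\big(M^2+|w-1|^2\big).\tag{3.1}$$

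*Proof.* Call $x\in P$ *bad* if $\sum_{|y-x|\le3}\mu(y)>M_0$. Consider the triangles formed by three mutual neighbours, none of them bad. On each one let $\alpha$ be the Whitney form with
$$\int_e\alpha=e^7$$
for every oriented side $e$, regarded as a complex number. This is the affine form whose tangential component is constant along each side, so the tangential components agree across sides.

If $u$ is a unit vector and $e=u+O(\delta)$, then
$$e^7=u^6(7e-6u)+O(\delta^2).\tag{3.2}$$
For $p$ in a triangle, its three sides are within $O(M(p))$ of three unit edge vectors of $\Lambda_p$. Both triples add up to zero. Thus (3.2) gives $\alpha=w\,dz+O(M)$ and $\nu=O(M^2)$.

Set $\alpha=0$ off the triangles, and multiply it by a Lipschitz cutoff that is $0$ within distance two of the bad points and $1$ beyond distance three. We have $M\ge M_0$ off the triangles and wherever the cutoff is not $1$, so both bounds persist.

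If $\partial Q$ meets one of these two sets, the right side of (3.1) is $\gtrsim1$ and there is nothing to prove. Otherwise deform $\partial Q$ to a closed edge path through the triangles it crosses. This changes $\oint\alpha$ by at most the integral of $CM^2$ over those triangles. Apply (3.2) to each edge, with $u$ the nearest sixth root of unity and $\delta=C(M+|w-1|)$. The terms $7e$ add up to zero, and the terms $6u$ lie in $6\Lambda$. ∎

We regard $1$-forms as real $2\times2$ matrix fields, so that $w\,dz$ is a rotation. The rigidity theorem of Müller, Scardia and Zeppieri [MSZ] states the following. For a disc $B$ and a matrix field $\beta\in L^2(B)$ whose curl is a finite measure, there is $\mathcal R\in SO(2)$ with
$$\|\beta-\mathcal R\|_{L^2(B)}\lesssim\|\operatorname{dist}(\beta,SO(2))\|_{L^2(B)}+|\operatorname{curl}\beta|(B).\tag{3.3}$$
By scaling, the constant does not depend on $B$. Applied to $\alpha$, this gives unimodular constants $w_B$ such that
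$$\|\alpha-w_B\,dz\|_{L^2(B)}+\|w-w_B\|_{L^2(B)}\lesssim\|M\|_{L^2(B)}+\|M\|_{L^2(B)}^2.\tag{3.4}$$

From now on we assume the hypotheses of Proposition 3.1 and rotate so that $w_{B_{10\ell}}=1$. Put $\beta=\alpha-dz$. In $B_{10\ell}$ we then have
$$\|\beta\|_2+\|w-1\|_2\lesssim T,\qquad|\operatorname{sym}\beta|\lesssim M+|w-1|^2.\tag{3.5}$$

### 3.2. The cost of dislocations

The trivial bound for the mass of $\nu$ is $T=g\ell^2\log\ell/\log\log\ell$. After smoothing we gain almost a full logarithm.

**Lemma 3.3.** $\|\nu*\phi_R\|_{L^1(B_{3\ell})}\lesssim g\ell^2$.

*Proof.* Let $r_0=\ell^{1/10}$. Choose a square grid of mesh $r_0$ such that the integral of $M^2+|w-1|^2$ over its $2$-neighbourhood in $B_{10\ell}$ is $O(T^2/r_0)$. At the centre of each square $Q\subset B_{9.5\ell}$ place a charge equal to the point of $6\Lambda$ nearest to $\int_Q\nu$. The resulting measure $b$ has mass $O(T)$, and hence $O(T)$ atoms. By (3.1), for vector fields $Z$ supported in $B_{9\ell}$,
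$$\Big|\int Z\cdot\nu-\int Z\cdot db\Big|\lesssim Tr_0\|\nabla Z\|_\infty+T^2r_0^{-1}\|Z\|_\infty.\tag{3.6}$$
Integration by parts gives $\int\nabla^\perp\chi\cdot\nu=-\int\operatorname{cof}(\nabla^2\chi):\beta$, which involves only $\operatorname{sym}\beta$. So (3.5) and (3.6) give, for $\chi$ supported in $B_{9\ell}$,
$$\Big|\int\nabla^\perp\chi\cdot db\Big|\lesssim\|M\|_{L^2(\operatorname{supp}\chi)}\|\nabla^2\chi\|_2+T^2r_0\|\nabla^2\chi\|_\infty+T^2r_0^{-1}\|\nabla\chi\|_\infty.\tag{3.7}$$

Let $m=\lceil2\log\log\ell\rceil$, $q=\ell^{1/(2m)}$ and $r_i=q^ir_0$, so that $r_m=\ell^{3/5}$. Two atoms belong to the same *$i$-cluster* if they are joined by a chain of atoms with steps at most $r_i$. An $i$-cluster has diameter $O(Tr_i)$. We consider only the $m$-clusters that meet $B_{4\ell}$, and their subclusters. Let $\mathcal B_i=\sum|b(\mathcal C)|$, summed over these $i$-clusters. We claim that, with $J\approx\log q$,
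$$\mathcal B_{i+1}\le\tfrac12\mathcal B_i+CT/J.\tag{3.8}$$

Fix an $(i+1)$-cluster $\mathcal C$. Let $\mathcal B_i(\mathcal C)$ be its contribution to $\mathcal B_i$. Form a set $Y$ by choosing one atom from each $i$-cluster in $\mathcal C$ with nonzero charge. Charges lie in $6\Lambda$, so $\#Y\le\mathcal B_i(\mathcal C)$. Write $n(y,t)=\#(Y\cap B(y,t))$ and $\rho_j=5^j\sqrt q\,r_i$, and let $J$ be maximal with $\rho_J\le r_{i+1}$.

Take a smooth $\varphi$ equal to one on $B_1$ and supported in $B_2$. For a unit vector $\xi$ define
$$\chi=\frac1J\sum_{j=0}^{J-1}\chi_j,\qquad\chi_j(p)=\sum_{y\in Y}\frac{\xi\cdot(p-y)}{n(y,3\rho_j)}\,\varphi\Big(\frac{p-y}{\rho_j}\Big).$$
The weights $1/n(y,3\rho_j)$ add up to $O(1)$ on any disc of radius $2\rho_j$. Hence $|\nabla\chi_j|\lesssim1$ and $|\nabla^2\chi_j|\lesssim1/\rho_j$. The support of $\chi_j$ has area $O(\rho_j^2\#Y)$, so
$$\|\nabla^2\chi\|_2^2\lesssim J^{-2}\sum_{j\le j'}5^{j-j'}\#Y\lesssim\frac{\#Y}J.$$
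If $y,y'\in Y$ and $|y-y'|\le2\rho_j$, then $n(y,\rho_j)\le n(y',3\rho_j)\le n(y,\rho_{j+1})$. It follows that
$$|\nabla\chi_j(y)-\xi|\lesssim\min\Big(1,\frac{n(y,\rho_{j+1})}{n(y,\rho_j)}-1\Big)\lesssim\log\frac{n(y,\rho_{j+1})}{n(y,\rho_j)}.$$
The logarithms telescope, and so $\nabla\chi=\xi+O(J^{-1}\log T)$ on $Y$.

Choose $\xi$ with $\xi^\perp\cdot b(\mathcal C)=|b(\mathcal C)|$ and apply (3.7). Moving the charge of each $i$-cluster to one of its atoms changes the left side by $O(T^2r_i\|\nabla^2\chi\|_\infty)=O(T^2/\sqrt q)$. We obtain
$$|b(\mathcal C)|\lesssim\|M\|_{L^2(\operatorname{supp}\chi)}\Big(\frac{\mathcal B_i(\mathcal C)}J\Big)^{1/2}+\frac{\log T}J\,\mathcal B_i(\mathcal C)+\frac{T^2}{\sqrt q}.$$
The supports for different $\mathcal C$ are disjoint. Also $\log T/J\lesssim\gamma$, and $T^3\le\sqrt q$ if $\gamma$ is small. Summing over $\mathcal C$ gives
$$\mathcal B_{i+1}\le C(T\mathcal B_i/J)^{1/2}+\tfrac14\mathcal B_i+C,$$
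which implies (3.8).

Since $\mathcal B_0\lesssim T$, iteration yields $\mathcal B_m\lesssim2^{-m}T+T/J\lesssim g\ell^2$. Finally apply (3.6) to $Z=Z_0*\phi_R$, with $|Z_0|\le1$ supported in $B_{3\ell}$. This gives $|\int Z\cdot\nu|\le\mathcal B_m+O(T^2r_m/R+T^2/r_0)$, and the error is $o(1)$. ∎

*Proof of Proposition 3.1.* Let $\mathcal G$ be the set of $p\in B_{2\ell}$ with $\int_{B(p,2R)}M^2\le\epsilon$. By Fubini's theorem, $|B_{2\ell}\setminus\mathcal G|\lesssim\epsilon\ell^2$. For $p\in\mathcal G$ let $B=B(p,2R)$ and write $w_B=e^{6i\theta(p)}$. By (3.4) and (3.5) we can take $\theta(p)=O(T/R)$.

Let $k=ik_0e^{i\theta(p)}$. For $|p'-p''|\le1$, the lattice structure near $p'$ gives
$$|e^{ik\cdot a(p')}-e^{ik\cdot a(p'')}|\lesssim M(p')+|w(p')-w_B|.$$
Join two points of $B(p,R)$ by $\lceil2R\rceil$ equal steps and average over the two points. By (3.4), the mean oscillation of $e^{ik\cdot a}$ on $B(p,R)$ is
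$$O\big(R\,\langle M+|w-w_B|\rangle_B\big)=O(\sqrt\epsilon).$$
This proves (a).

For (b), let $\alpha_R=\alpha*\phi_R$. On $\mathcal G$, (3.4) gives $\alpha_R=e^{6i\theta}dz+O(1/R)$. By (3.5),
$$\|\operatorname{dist}(\alpha_R,SO(2))\|_{L^2(B_{3\ell})}\lesssim\sqrt T+T^2/R\lesssim\sqrt T.$$
Cover $B_\ell$ by discs of radius $|h|$ with bounded overlap, and apply (3.3) to $\alpha_R$ on their doubles. Using Cauchy–Schwarz and Lemma 3.3, we get
$$\big\langle|\alpha_R(\cdot+h)-\alpha_R|\big\rangle_{B_\ell}\lesssim\frac{\sqrt T}\ell+g|h|\le\frac1R+g|h|.$$
Since $1/R\le g|h|$, Chebyshev's inequality gives (b). ∎

## 4. Waves carried by a crystal

For Theorem 1.2 we need a coherent disc that may contain many defects, and (3.3) is then too weak. We use instead the fact that the first Fourier modes of a triangular lattice solve the same Helmholtz equation in every orientation.

**Proposition 4.1.** *Let $\epsilon>0$ be small and $\ell\ge\epsilon^{-3}$. If $\int_{B_{500\ell}}M\le\epsilon^2\ell$, then $B_\ell$ is $C\sqrt\epsilon$-coherent with a wave vector $k$ satisfying $1\le|k|\le10$.*

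*Proof.* **Step 1: an approximate wave.** Let $W_p(z)=\sum_ke^{ik\cdot(z-a(p))}$, summed over the six vectors of length $k_0$ perpendicular to the unit edges of $\Lambda_p$. This function has the periods of $\Lambda_p$, and $(\Delta+k_0^2)W_p=0$. If $|p-p'|\le1$, then $W_p-W_{p'}$ and its derivatives up to order two are
$$O\big((M(p)+M(p'))(1+|z-p|)\big).\tag{4.1}$$
Hence the bounded function $f(z)=\int\phi(z-p)W_p(z)\,dp$ satisfies
$$|f(z)-W_z(z)|+|(\Delta+k_0^2)f(z)|\lesssim M(z)+\langle M\rangle_{B(z,1)}.$$
Put $r=(\ell/\epsilon)^{1/2}$ and
$$e(p)=r^{-1}+M(p)+\langle|f-W_p|\rangle_{B(p,r)},\qquad H=r^{-2}+|(\Delta+k_0^2)f|*\phi_r.$$
Joining $p$ to a point of $B(p,r)$ by $\lceil r\rceil$ equal steps and using (4.1), we get
$$\langle e+\ell H\rangle_{B_{400\ell}}\lesssim\frac1r+\frac\ell{r^2}+\frac{r^2+\ell}{\ell^2}\int_{B_{500\ell}}M\lesssim\epsilon.\tag{4.2}$$

**Step 2: directional components.** Let $v_\theta=e^{i\theta}$, $k_\theta=k_0v_\theta$, and $G_\theta=(fe^{-ik_\theta\cdot z})*\phi_r$. Then $|G_\theta|\lesssim1$ and $|\nabla G_\theta|\lesssim1/r$. We need three further properties.

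First, convolving the identity $(\Delta+2ik_\theta\cdot\nabla)(fe^{-ik_\theta\cdot z})=e^{-ik_\theta\cdot z}(\Delta+k_0^2)f$ with $\phi_r$ gives
$$|\partial_{v_\theta}G_\theta|\lesssim H.\tag{4.3}$$

Second, $|G_\theta(p)|=|\widehat u(k_\theta)|$, where $u=f(p+\cdot)\phi_r$. Here $\|\widehat u\|_2\lesssim1/r$ and $\|\nabla\widehat u\|_2\lesssim1$. The trace inequality on the circle of radius $k_0$ gives
$$\int_0^{2\pi}|G_\theta(p)|^2d\theta\lesssim\|\widehat u\|_2^2+\|\widehat u\|_2\|\nabla\widehat u\|_2\lesssim\frac1r.\tag{4.4}$$

Third, replacing $f$ by $W_p$ gives
$$G_\theta(p)=\Gamma_\theta(p)\,e^{-ik_\theta\cdot a(p)}+O(e(p)),\qquad\Gamma_\theta(p)=\sum_k\widehat\phi\big(r(k-k_\theta)\big)\ge0,\tag{4.5}$$
with the same six vectors $k$. Here we dropped factors $e^{i(k-k_\theta)\cdot(p-a(p))}$, at a cost $O(1/r)$ off $U$. The function $\Gamma_\theta$ has period $\pi/3$ in $\theta$.

**Step 3: one orientation dominates.** Let $b_\theta=|G_\theta|^3$ and $\theta'=\theta+2\pi/3$. By (4.3) and (4.5),
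$$|\partial_{v_\theta}b_\theta|\lesssim|G_\theta|^2H,\qquad|b_\theta-b_{\theta'}|\lesssim(|G_\theta|^2+|G_{\theta'}|^2)\,e.$$
Decompose a vector $h$, with $|h|\le200\ell$, along $v_\theta$ and $v_{\theta'}$. Use $b_\theta$ for the first displacement and $b_{\theta'}$ for the second. This gives
$$\int_{B_{100\ell}}|b_\theta(\cdot+h)-b_\theta|\lesssim\int_{B_{400\ell}}(|G_\theta|^2+|G_{\theta'}|^2)(e+\ell H).$$
Integrate in $\theta$ using (4.4) and (4.2), and average in $h$. We find $p_0\in B_{100\ell}$ with $e(p_0)\lesssim\epsilon$ and
$$\int_0^{2\pi}\big\langle|b_\theta-b_\theta(p_0)|\big\rangle_{B_{100\ell}}\,d\theta\lesssim\frac\epsilon r.$$
By (4.5), $b_\theta(p_0)=1+O(\sqrt\epsilon)$ on an interval of angles of length $\sqrt\epsilon/r$. For some $\theta$ in that interval, $\langle|b_\theta-1|\rangle_{B_{100\ell}}\lesssim\sqrt\epsilon$.

Write $u\simeq u'$ when the mean of $|u-u'|$ on the stated disc is $O(\sqrt\epsilon)$. For $j=1,2,3$, let $v_j,k_j,G_j$ correspond to the angle $\theta+2\pi j/3$, and put $g_j=e^{-ik_j\cdot a}$. We have shown that $|G_3|\simeq1$ on $B_{100\ell}$. By (4.5) it follows that $\Gamma_\theta\simeq1$ and $G_j\simeq g_j$ there. Together with (4.3) and $k_1+k_2+k_3=0$, this gives
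$$g_1g_2g_3=1,\qquad g_j(\cdot+tv_j)\simeq g_j\ \text{ on }B_{40\ell},\quad|t|\le40\ell.\tag{4.6}$$

**Step 4: the phase is linear.** For $|t|\le3\ell$ let $Z_t=g_1(\cdot+tv_2)\overline{g_1}$. By (4.6), $Z_t\simeq\overline{g_3(\cdot+tv_2)}\,g_3$. So $Z_t$ is nearly invariant under translations along both $v_1$ and $v_3$, and it is therefore nearly constant:
$$Z_t\simeq c(t):=\big\langle G_1(\cdot+tv_2)\overline{G_1}\big\rangle_{B_{4\ell}}\quad\text{on }B_{4\ell}.$$
The function $c$ is $O(1/r)$-Lipschitz, and $|c|=1+O(\sqrt\epsilon)$. Let $\lambda$ be its continuous argument, with $\lambda(0)=0$. From $Z_{t+t'}=Z_t(\cdot+t'v_2)Z_{t'}$ and continuity,
$$\lambda(t+t')=\lambda(t)+\lambda(t')+O(\sqrt\epsilon)\qquad\text{for }|t|,|t'|,|t+t'|\le3\ell.$$
Put $\omega=\lambda(3\ell)/(3\ell)=O(1/r)$, and let $A$ be the maximum of $|\lambda(t)-\omega t|$ on $[0,3\ell]$. Compare $t$ with $2t$ on the first half of this interval, and with $3\ell-t$ on the second half. This gives $A\le A/2+O(\sqrt\epsilon)$. Hence $c(t)=e^{i\omega t}+O(\sqrt\epsilon)$ for $|t|\le3\ell$.

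Define $\xi$ by $\xi\cdot v_1=0$ and $\xi\cdot v_2=\omega$. Then $g_1(\cdot+h)\simeq e^{i\xi\cdot h}g_1$ on $B_\ell$ for all $|h|\le2\ell$. Averaging in $h$ shows that $g_1(p)e^{-i\xi\cdot p}$ is $\simeq$ a unimodular constant on $B_\ell$. Since $|\xi|\lesssim1/r$ and $|a(p)-p|\le1$ off $U$, the proposition holds with $k=-(k_1+\xi)$. ∎

## 5. From coherent discs to the spherical cap discrepancy

It remains to turn coherence into discrepancy. Let $X=LX_N$ be as in Theorem 1.5, and let $\ell=o(L)$. Given $z\in S$, rotate so that $z=(0,0,L)$ and put $q(p)=(p,\sqrt{L^2-|p|^2})$. Let $P$ be the set of $p\in B_{1000\ell}$ with $q(p)\in X$.

The projection shortens distances, with relative error $O(\ell^2/L^2)$. Averaging over $z$, we find for each $j\in\{1,2\}$ a point $z$ for which
$$\int_{B_{500\ell}}M^j\lesssim\frac{\ell^2}N\Big(|U|+\sum_{x\in X}\mu(x)^j\Big)+\ell^2\Big(\frac\ell L\Big)^{2j}.\tag{5.1}$$
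The quantities on the right refer to $X$.

**Lemma 5.1.** *There is an absolute $\epsilon_0>0$ with the following property. Let $1/\epsilon_0\le R\le\ell\le R^2$, let $K\in\mathbb R^3$ with $1\le|K|\le20$, and let $p_1,\dots,p_n\in B_{2\ell}$ satisfy*
$$|p_i-p_j|\ge R,\qquad|K\cdot(q(p_i)-q(p_j))|\le R\qquad(i\ne j).$$
*Suppose that each $B(p_j,R)$ is $\epsilon_0$-coherent with a wave vector $k_j$, $|k_j|\geq1$, and that $K\cdot q(p)-k_j\cdot p$ oscillates by at most $\epsilon_0$ on it. Then $N\mathcal D(X_N)\gtrsim R\sqrt n$.*

*Proof.* Let $\mathfrak m$ be the counting measure of $X$ minus the uniform measure of mass $N$ on $S$. Fix a Schwartz function $\varphi\ge0$ on $\mathbb R^3$, positive on the unit ball, with spectrum in the unit ball. Put $\rho=R/A$, where $A$ is a large constant, and
$$W_j(q)=\varphi\Big(\frac{q-q(p_j)}\rho\Big)e^{iK\cdot q}.$$
There are $\gtrsim\rho^2$ points of $X$ within distance $\rho$ of $q(p_j)$, because $U$ occupies little of $B(p_j,R)$. By coherence, the points above $B(p_j,R)$ contribute to $\int W_j\,d\mathfrak m$ a sum of modulus at least $c\rho^2-C\epsilon_0R^2$. The uniform measure above this disc contributes $O(R+\epsilon_0R^2)$, by one integration by parts. The rest of $S$ contributes $O(\rho^2/A)$.

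Fix $A$ large and then $\epsilon_0$ small. For suitable unimodular $z_j$, the function $W=\sum z_jW_j$ satisfies
$$\Big|\int W\,d\mathfrak m\Big|\gtrsim n\rho^2.\tag{5.2}$$

Move the origin to $q(p_1)$. Fourier inversion in polar coordinates gives
$$W(q)=\int_{\mathbb S^2}h_\omega(\omega\cdot q)\,d\omega,\qquad h_\omega(t)=(2\pi)^{-3}\int_0^\infty\widehat W(\lambda\omega)e^{i\lambda t}\lambda^2d\lambda.$$
Every half-space has $\mathfrak m$-measure at most $N\mathcal D(X_N)$ in modulus. Hence
$$\Big|\int W\,d\mathfrak m\Big|\le N\mathcal D(X_N)\int_{\mathbb S^2}\|h_\omega'\|_1\,d\omega.$$
As $\widehat W$ is supported in $B(K,1/\rho)$, only directions with $|\omega-K/|K||\lesssim1/\rho$ occur. For these we use $\|h_\omega'\|_1\lesssim\rho^{1/2}\|(1+|t|/\rho)h_\omega'\|_2$, followed by Cauchy–Schwarz in $\omega$ and Plancherel's theorem. With norms taken in $\mathbb R^3$, this gives
$$\int_{\mathbb S^2}\|h_\omega'\|_1\,d\omega\lesssim\rho^{-1/2}\Big(\|W\|_2+\rho^{-1}\|(K\cdot q)W\|_2+\rho^{-2}\big\||q|W\big\|_2\Big).$$
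By the hypotheses on the centres, each term in the parentheses is $O((n\rho^3)^{1/2})$. Comparing with (5.2) proves the lemma. ∎

*Proof of Theorem 1.2.* Since $s_*^3\kappa\lesssim N$, we have $F\lesssim(NF/s_*)^{1/2}$. Theorem 1.5 and Cauchy–Schwarz then give
$$|U|+\sum\mu\lesssim F+(NF/s)^{1/2}\lesssim N/\ell_*,\qquad\ell_*=(s_*N/\kappa)^{1/4}.$$
Note that $(N/\log N)^{1/4}\lesssim\ell_*\lesssim N^{1/3}$. Take $\ell=c\ell_*$ with $c$ small. By (5.1) with $j=1$,
$$\int_{B_{500\ell}}M\lesssim(c+c^3)\ell.$$
Proposition 4.1 shows that $B_\ell$ is $\epsilon_0$-coherent with some wave vector $k$. Lemma 5.1 with $n=1$, $R=\ell$ and $K=(k,0)$ gives $N\mathcal D(X_N)\gtrsim\ell_*$. ∎

*Proof of Theorem 1.1.* Constants may now depend on $s$. Theorem 1.5 gives $|U|+\sum\mu^2\lesssim(N\log N)^{1/2}$. Fix a small $\epsilon$, and choose $\ell=N^{1/4+o(1)}$ so that the parameter $T$ of Proposition 3.1 satisfies
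$$T/\ell^2=C(\log N/N)^{1/2}$$
with $C$ large. By (5.1) with $j=2$, that proposition applies, and
$$g\approx\frac{\log\log N}{(N\log N)^{1/2}},\qquad\log T\approx\frac{\log N}{\log\log N},\qquad R^2=o(L).\tag{5.3}$$

We look for many coherent discs on one horizontal line whose orientations vary linearly. Consider the integers $j$ with $1/(gR)\le jR\le\ell$. We have $gR^2\le1$ and $gR\ell\ge T^{1/4}$, so $\sum1/j\gtrsim\log T$ over this range.

Choose $p\in B_\ell$ and $\beta\in[-2C_1g,2C_1g]$ independently and uniformly, and let $p_j=p+jR$. By Proposition 3.1(b), the event
$$p,p_j\in\mathcal G,\qquad|\theta(p_j)-\theta(p)-\beta jR|\le\epsilon/R\tag{5.4}$$
has probability $\gtrsim1/(gR^2j)$. So there are $p$ and $\beta$ for which (5.4) holds for
$$n\gtrsim\frac{\log T}{gR^2}$$
values of $j$.

Define $K=(K',K_3)\in\mathbb C\times\mathbb R$ by
$$K_3=k_0\beta L,\qquad K'=ik_0-k_0\theta(p)+k_0\beta p.$$
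By (5.3), $|K|=k_0+o(1)$. On $B(p_j,R)$, the gradient of $K\cdot q$ is
$$K'-k_0\beta p_j+O\Big(\frac RL+\frac{\ell^3}{L^3}\Big)=ik_0-k_0\big(\theta(p)+\beta jR\big)+o(1/R).$$
By (5.4) and $\theta^2=o(1/R)$, this equals $ik_0e^{i\theta(p_j)}+O(\epsilon/R)$. Moreover,
$$|K\cdot(q(p_i)-q(p_j))|\lesssim\ell\Big(\frac TR+\frac\ell L\Big)=o(R).$$
In view of Proposition 3.1(a), all the hypotheses of Lemma 5.1 hold if $\epsilon$ is small. We conclude that
$$N\mathcal D(X_N)\gtrsim R\sqrt n\gtrsim\Big(\frac{\log T}g\Big)^{1/2}\approx N^{1/4}\frac{(\log N)^{3/4}}{\log\log N}.$$
The last assertion of the theorem follows from (1.1). ∎
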